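\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}
\def\Gg{{\mathfrak g}}
\def\BC{{\mathbb C}}
\def\BZ{{\mathbb Z}}
\def\BR{{\mathbb R}}
\def\BA{{\mathbb A}}
\def\CA{{\mathcal A}}
\def\DD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}
\def\CG{{\mathcal G}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CQ{{\mathcal Q}}
\def\CT{{\mathcal T}}
\def\CW{{\mathcal W}}
\def\one{{\mathbf 1}}
\def\ss{{\rm ss}}
\def\mix{{\rm mix}}
\def\Fl{{\rm Fl}}
\def\Gr{{\rm Gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
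\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Exotic sheaves on quiver varieties]{Exotic sheaves and canonical bases for quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Nakajima quiver variety, attached to an arbitrary quiver and a generic stability condition, carries for every generic slope a tilting bundle whose endomorphism algebra is Koszul. The indecomposable summands of this bundle form a canonical basis of the equivariant $K$-group, characterized in Lusztig's manner by a bar involution and an inner product. The same holds for the Hamiltonian reduction, at a generic character, of the cotangent bundle of a representation of any connected reductive group.
\end{abstract}
\maketitle

\section{Introduction}
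\subsection{}
Let $e$ be a nilpotent element of a complex simple Lie algebra, and let $\widetilde S_e$ be the Springer resolution of the transversal slice to its orbit in the nilpotent cone. Lusztig \cite{L1} introduced a bar involution and an inner product on the equivariant $K$-group of $\widetilde S_e$, and conjectured that the bar-invariant elements of norm $1$ modulo $v$ form a signed basis. He also conjectured that this basis governs the composition multiplicities of non-restricted modules, both for Lie algebras in positive characteristic and for quantum groups at roots of unity. Bezrukavnikov and Mirkovi\'c \cite{BM} established the existence of the basis, and the multiplicity formula in large characteristic. Tanisaki \cite{T} obtained the quantum formula for regular blocks with unipotent Frobenius character, at roots of unity of suitable odd prime power order. For recent work in this setting see \cite{Vu}, \cite{BBMY}.

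These proofs have two parts. In the first, the module category is identified with a category of exotic sheaves, whose projective objects are the summands of a tilting bundle. In the second, one shows that the endomorphism algebra of this bundle is non-negatively graded with semisimple degree zero part. The numerical answer comes from the second part (see \cite[Section 10]{T}). It forces the summands to be the canonical basis, and by an argument of Kaledin it implies that the algebra is Koszul \cite[5.5]{BM}.

\subsection{}
Kaledin \cite{K} constructed tilting bundles on general symplectic resolutions by quantization in positive characteristic. The positivity of the grading, the Koszul property and the existence of canonical bases are expected in this generality too. Precise conjectures were formulated by Hikita \cite{Hk} for resolutions with finitely many torus fixed points.

Besides Slodowy varieties, the known cases are hypertoric varieties \cite{MW}, \cite{SV}, and resolved Coulomb branches, which Webster \cite{W} treats through KLRW algebras and which include the quiver varieties of finite and affine type $A$. For Dynkin quivers the canonical bases proposed in \cite{L2} were constructed at the level of $K$-groups in \cite{VV}, \cite{N2}. The non-abelian cases rely on a Lie algebra or on a dual gauge theory attached to the variety. To our knowledge no Koszul tilting bundle has been constructed on a general quiver variety. In this paper we construct one for every quiver, loops and multiple edges being allowed.

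\subsection{}\label{ss:setting}
Let $G$ be a connected reductive group over $\BC$ of rank $r$, with Lie algebra $\Gg$, Weyl group $W$ and weight lattice $\Lambda$. Let $V(\lambda)$ be the irreducible module with highest weight $\lambda\in\Lambda^+$. Let $N$ be a finite-dimensional $G$-module whose weights span $\Lambda_\BR$. Put $M=N\oplus N^*$, and let $\mu:M\to\Gg^*$ be the moment map. We fix a character $\theta$ of $G$ satisfying
\begin{itemize}
\item[(a)] $\theta$ lies on no hyperplane of $\Lambda_\BR$ spanned by weights of $N\oplus\Gg$.
\end{itemize}
Then $G$ acts on the $\theta$-semistable locus $M^\ss$ with finite stabilizers, and
\[
X=[(\mu^{-1}(0)\cap M^\ss)/G]
\]
is a smooth symplectic Deligne--Mumford stack, proper over an affine cone. We assume that it is non-empty. If $N$ is the space of framed representations of a quiver with dimension vector $\mathbf v$, then (a) holds as soon as $\theta\cdot\mathbf u\ne0$ for $0<\mathbf u\leqq\mathbf v$. So every chamber contains such a $\theta$, and $X$ is the quiver variety of \cite{N1}.

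The group $\BC^\times$ acts on $X$ through the dilations of $M$. We also fix a torus $H\subset GL(N)$ which commutes with $G$ and contains the scalars. Set
\[
\Sigma=\sum_\gamma[-\tfrac12,\tfrac12]\,\gamma\subset\Lambda_\BR,
\]
where $\gamma$ runs over the weights of $N$ with multiplicity. By a \emph{generic slope} we mean a point $\delta\in\Lambda_\BR^W$ such that
\begin{itemize}
\item[(b)] the boundary of $\delta+\Sigma$ does not meet $\Lambda$.
\end{itemize}
For example, $t\theta$ is a generic slope for all real $t$ outside a discrete set.

\begin{theorem}\label{thm:main}
There are $H\times\BC^\times$-equivariant vector bundles $\CE_\lambda$ $(\lambda\in\Lambda^+)$ on $X$, and for each generic slope $\delta$ a finite set $\Theta_\delta\subset\Lambda^+$, such that $\CE=\bigoplus_{\lambda\in\Theta_\delta}\CE_\lambda$ has the following properties.
\begin{itemize}
\item[(i)] $\CE$ is a tilting bundle: $\Ext^n(\CE,\CE)=0$ for $n\ne0$, and $\CE$ generates $D^b(\coh X)$.
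\item[(ii)] For the grading of $A=\End(\CE)^{\rm op}$ given by $\BC^\times$ we have $A_k=0$ for $k<0$ and $A_0=\BC^{\Theta_\delta}$.
\item[(iii)] $A$ is Koszul.
\end{itemize}
The set $\Theta_\delta$ and the graded algebra $A$ do not depend on $\theta$.
\end{theorem}

By (i) we have $D^b(\coh X)\cong D^b({\rm mod}(A))$. The objects corresponding to $A$-modules will be called exotic sheaves of slope $\delta$.

\subsection{}
Let $K(X)$ be the Grothendieck group of $H\times\BC^\times$-equivariant coherent sheaves on $X$. We write $\langle1\rangle$ for the shift of the $\BC^\times$-grading, and set $v[F]=[F\langle-1\rangle]$. Using equivariant extension groups we define
\[
([F],[F'])=\sum_{n,k}(-1)^n\dim\Ext^n(F,F'\langle k\rangle)\,v^k\in\BZ((v)).
\]
By Halpern-Leistner and Sam \cite{HLS}, each object on $X$ has a distinguished extension, depending on $\delta$, to the derived zero fiber of $\mu$. The character of the fiber of this extension at $0\in M$ gives a $\BZ[v^{\pm1}]$-linear map
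\[
\ch_\delta:K(X)\to R(G\times H)[v^{\pm1}],
\]
where $R(G\times H)$ is the representation ring. The normalization is given in \eqref{eq:ch}. Let $\widetilde\Theta_\delta$ be the set of pairs $\sigma=(\lambda,\chi)$, with $\lambda\in\Theta_\delta$ and $\chi$ a character of $H$. We put $\CE_\sigma=\CE_\lambda\otimes\chi$, and let $\CL_\sigma$ be the simple quotient of $\CE_\sigma$ in the category of equivariant exotic sheaves.

\begin{theorem}\label{thm:basis}
\begin{itemize}
\item[(i)] The map $\ch_\delta$ is injective, and its image is stable under $f(v)\mapsto(-1)^rf(v^{-1})$. Let $x\mapsto\bar x$ be the resulting involution of $K(X)$.
\item[(ii)] The classes $[\CE_\sigma]$ $(\sigma\in\widetilde\Theta_\delta)$ form a $\BZ[v^{\pm1}]$-basis of $K(X)$, and
\[
\{\pm[\CE_\sigma]\}=\{x\in K(X)\mid \bar x=x,\ (x,x)\in1+v\BZ[[v]]\}.
\]
\item[(iii)] We have $([\CE_\tau],[\CL_\sigma])=\delta_{\tau\sigma}$, and
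\begin{align*}
\sum_k[\CE_\sigma:\CL_\tau\langle-k\rangle]\,v^k&=([\CE_\tau],[\CE_\sigma]),\\
\sum_i\dim\Ext^i(\CL_\sigma,\CL_\tau\langle-i\rangle)\,(-v)^{-i}&=([\CL_\sigma],[\CL_\tau]).
\end{align*}
\end{itemize}
\end{theorem}

Thus the multiplicities and the extension groups of exotic sheaves are determined by the $K$-group alone, as they are for Springer fibers.

\subsection{}
Our construction takes place on the nilpotent cone $\CN$ of the gauge group $G$. Koszul duality replaces sheaves on $[\mu^{-1}(0)/G]$ by modules over a family $C$ of Clifford algebras on $\Gg$. The bundles $\CE_\lambda$ come from the simple $C$-modules in the category of perverse coherent sheaves on $\CN$. Simplicity gives the positivity of the grading. The main difficulty is the vanishing of the higher extension groups on $X$. We reduce it to a bound on the weights of certain complexes formed from the images of commuting nilpotent operators. Under the equivalences of Arkhipov and Bezrukavnikov \cite{AB}, \cite{B2}, these complexes become the stalk and the costalk of a pure perverse sheaf on a Beilinson--Drinfeld Grassmannian of the Langlands dual group, and the bound follows from Gabber's purity theorem.

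Several ingredients have antecedents. The complexes just mentioned have the form of those of Cattani--Kaplan--Schmid \cite{CKS} and Kashiwara--Kawai \cite{KK}. The relation between simple perverse coherent sheaves and tilting objects, which corresponds to $N=0$, is due to Bezrukavnikov \cite{B3}; see also \cite{AH}. Perverse coherent sheaves were combined with Koszul duality, for another purpose, by Cautis and Williams \cite{CW}. The nilpotency of the singular support in a window category appears in the work of P\u adurariu and Toda \cite{PT}.

\subsection{}
What we extend is the second of the two parts described above. We do not identify our exotic sheaves with modules over a quantization of $X$ in positive characteristic or at a root of unity. Nor do we compare our bar involution with those of \cite{L2} and \cite{Hk}, which are defined for special classes of varieties.

\subsection{}
Section 2 introduces the Clifford algebra and recalls the theorem of \cite{HLS}. Section 3 deals with weights of perverse coherent sheaves. The purity statement is proved in Section 4 and applied to Clifford modules in Section 5. Theorem \ref{thm:main} is proved in Section 6, and Theorem \ref{thm:basis} in Section 7.

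\subsection{}
For a graded module $Y$ we put $Y(j)_k=Y_{j+k}$, and the same convention applies to $\langle j\rangle$. Morphisms are equivariant and of degree zero unless a ring appears as a subscript. Thus $\Ext^i_C(Y,Y')$ is the graded space of all extensions of $C$-modules. A \emph{constituent} of an object in a triangulated category with a $t$-structure is a composition factor of one of its cohomology objects.

\section{Hamiltonian reductions and Clifford algebras}
\subsection{The Clifford algebra}
Let $\nu$ be the number of positive roots of $G$. The weight of a vector with respect to the scalars in $H$ is called its \emph{height}. So $N$ has height $1$ and $N^*$ has height $-1$.

We grade $S=\CO(\Gg)$ by placing $\Gg^*$ in degree $2$. For a $G$-module $V$, let
\[
\xi_V:V\otimes S\to V\otimes S(2)
\]
be the map whose fiber at $x\in\Gg$ is the action of $x$. Let $C$ be the $S$-algebra generated by $M$, placed in degree $1$, subject to $z^2=\mu(z)\in\Gg^*$ for $z\in M$. In other words, $N$ and $N^*$ generate exterior algebras, and
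\begin{equation}\label{eq:cliff}
n^*n+nn^*=\langle n^*,\xi_Nn\rangle\qquad(n\in N,\ n^*\in N^*).
\end{equation}
Multiplication gives $C\cong\bigwedge N\otimes S\otimes\bigwedge N^*$.

We denote by $D(S)$ and $D(C)$ the bounded derived categories of finitely generated graded $G\times H$-equivariant modules over $S$ and $C$. Since $C$ is free over $S$ and $S$ has finite global dimension, every object of $D(C)$ is represented by a bounded complex of $C$-modules which are free of finite rank over $S$. We use such representatives throughout. Let $\DD\subset D(S)$ and $\DD_C\subset D(C)$ consist of the objects whose cohomology is supported on $\CN$. We put
\[
\one=\BC[-\nu](\nu)\in\DD_C .
\]

\subsection{Koszul duality}
Put $R=\CO(M)$. We give $R\otimes S$ the bigrading in which $M^*$ has bidegree $(1,-1)$ and $\Gg^*$ has bidegree $(0,2)$. The function $\mathsf w(z,x)=\langle\mu(z),x\rangle$ has bidegree $(2,0)$. A \emph{factorization} is a bigraded $G\times H$-equivariant free $R\otimes S$-module $P$ of finite rank with an endomorphism $D$ of bidegree $(1,0)$ satisfying $D^2=\mathsf w$.

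Let $\{z_a\}$ and $\{z^a\}$ be dual bases of $M$ and $M^*$. A complex $(Y,\partial)$ as above gives the factorization
\[
\kappa(Y)=Y\otimes R,\qquad D=\partial+(-1)^i\sum_az_a\otimes z^a\quad\text{on }Y^i\otimes R .
\]
The functor $\kappa$ is an equivalence from $D(C)$ to the homotopy category of factorizations. This is the Bernstein--Gelfand--Gelfand correspondence over the base $S$ (cf.\ \cite{Po}), and we recall the reason. Let $R^\vee$ be the graded dual of $R$. The Koszul complex $C\otimes_S(R^\vee\otimes Y)$ is a free resolution of $Y$, as one sees by filtering $C$ so as to reduce to the exterior algebra. It gives
\begin{equation}\label{eq:RHom}
\RHom_C(Y,Y')=\Hom_S(Y,Y')\otimes R,
\end{equation}
the differential being the supercommutator with $D$. Hence $\kappa$ is fully faithful. A quasi-inverse sends $P$ to the Koszul complex $C\otimes_S(R^\vee\otimes_RP)$, which is quasi-isomorphic over $S$ to $P/M^*P$.

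\subsection{Windows}
Put $\Lambda_\delta=\Lambda^+\cap(\delta+\Sigma)$. Let $\CW_\delta\subset D(C)$ consist of the objects $Y$ such that the $G$-module $\Tor^S(Y,\BC)$ involves only $V(\lambda)$ with $\lambda\in\Lambda_\delta$. The following is the theorem of Halpern-Leistner and Sam, rewritten by means of $\kappa$.

\begin{proposition}\label{prop:window}
There is a triangulated functor $\Phi:D(C)\to D^b(\coh^{H\times\BC^\times}X)$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi$ commutes with tensoring by $G\times H$-modules, $\Phi(\one)=\CO_X$, and $\Phi(Y(1))=\Phi(Y)[1]\langle-1\rangle$.
\item[(ii)] The sheaf $\CE xt^n(\Phi Y,\Phi Y')$, regarded as an equivariant sheaf on $M^\ss$, is the restriction of the $R$-module $\bigoplus_{i+j=n}\Ext^i_C(Y,Y')_j$.
\item[(iii)] For every generic slope $\delta$, the restriction of $\Phi$ to $\CW_\delta$ is an equivalence.
\end{itemize}
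\end{proposition}
\begin{proof}
Restrict $\kappa(Y)$ to $M^\ss\times\Gg$. Since $\mu$ is smooth on $M^\ss$, Kn\"orrer periodicity \cite{Hr} identifies factorizations on this set with complexes on $X$. The sum of the two degrees becomes the cohomological degree, and the negative of the second one becomes the $\BC^\times$-degree. This identification is local on $M^\ss$, and it takes $\kappa(\BC)$ to $\CO_X$ up to shifts. After normalizing the shifts we obtain $\Phi$, and (i), (ii) follow from \eqref{eq:RHom}.

The representation $Q=M\times\Gg$ is self-dual, and its window polytope in the sense of \cite{HLS} is $\Sigma$. By (a), (b) and \cite[Theorem 3.2]{HLS}, restriction identifies the subcategory of $D^b(\coh[Q/G])$ generated by the $V(\lambda)\otimes\CO_Q$ $(\lambda\in\Lambda_\delta)$ with $D^b(\coh[Q^\ss/G])$. By \cite[5.1]{HLS} the same is true for factorizations built from these bundles, and the critical locus of $\mathsf w$ in $Q^\ss$ is contained in $M^\ss\times\Gg$. The additional torus actions are carried along as gradings. Finally, after splitting off contractible summands, the generators of $\kappa(Y)$ form the space $\Tor^S(Y,\BC)$. This gives (iii).
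\end{proof}

For $Y,Y'\in\CW_\delta$ we therefore have
\begin{equation}\label{eq:dict}
\Ext^n(\Phi Y,\Phi Y'\langle k\rangle)=\Hom(Y,Y'[n+k](-k)).
\end{equation}

\begin{lemma}\label{lem:nilp}
We have $\CW_\delta\subset\DD_C$.
\end{lemma}
\begin{proof}
Let $Y\in\CW_\delta$, and let $f\in S^G$ be homogeneous of degree $k>0$. By \eqref{eq:dict}, the action of $f^m$ on $Y$ is an element of $\Ext^{mk}(\Phi Y,\Phi Y\langle-mk\rangle)$. This group vanishes for large $m$ because $X$ is smooth.
\end{proof}

\section{Perverse coherent sheaves}
The torus $H$ acts trivially on $\Gg$, so it merely splits each object of $D(S)$ according to its characters. We omit it in this section and the next.

\subsection{Simple objects}\label{ss:simple}
Let $\CA_0$ be the heart of the middle perverse $t$-structure on $D^b(\coh^{G\times\BC^\times}\CN)$, normalized so that $\CO_\CN\in\CA_0$. We use the following facts from \cite{B1} and \cite{Ac}. (These references, and \cite{B2} below, consider simple or semisimple groups. The reductive case follows by passing to a finite cover which is a product of a torus and simple groups.)
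\begin{itemize}
\item[(P1)] $\CA_0$ has finite length, and $D^b(\CA_0)\cong D^b(\coh^{G\times\BC^\times}\CN)$. It is stable under $(1)$, under tensoring by $G$-modules, and under $\RHom_{\CO_\CN}(-,\CO_\CN)$. Its simple objects are the intermediate extensions of irreducible equivariant vector bundles on the orbits, and they remain simple when the grading is forgotten. In particular $V(\lambda)\otimes\one$ is simple.
\item[(P2)] For $\lambda\in\Lambda^+$, let $J_\lambda$ be the derived direct image of the line bundle $\CO(\lambda)$ under the Springer resolution. Then $J_\lambda\in\CA_0$ has a simple socle, which we label by $\lambda$. This labels the simple objects, up to shift of grading, bijectively by $\Lambda^+$. The other composition factors of $J_\lambda$ have labels $<\lambda$ in the dominance order.
\end{itemize}

\subsection{Central sheaves}
Fix a finite field $\mathbb F_q$, an isomorphism $\overline{\mathbb Q}_\ell\cong\BC$ and a square root of $q$. We write $\{j\}$ for the Tate twist which raises weights by $j$. Let $\Fl$ be the affine flag variety of the split group over $\mathbb F_q$ which is Langlands dual to $G$. Let $\CP$ be the category of Iwahori-equivariant perverse sheaves on $\Fl\otimes\overline{\mathbb F}_q$, and let $\CP^\mix$ be the category of mixed ones on $\Fl$. Let $\CQ$ be the quotient of $\CP$ by the Serre subcategory generated by the simple objects $IC_y$ with $y$ not minimal in $WyW$. Let $\CQ^\mix$ be the quotient of $\CP^\mix$ by the objects which vanish in $\CQ$.

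To a $G$-module $V$, Gaitsgory \cite{G} attaches a central sheaf $Z_V\in\CP^\mix$. It is the sheaf of nearby cycles of the weight zero Satake sheaf of $V$. Its monodromy is unipotent, with logarithm $n_V:Z_V\to Z_V\{2\}$. Convolution with $Z_V$ is exact and passes to $\CQ$ and $\CQ^\mix$. By \cite[Section 3]{AB} there is a monoidal functor $\mathsf Z$ from free $G$-equivariant $\CO_\CN$-modules to $\CP$ such that
\[
\mathsf Z(V\otimes\CO_\CN)=Z_V,\qquad \mathsf Z(\xi_V)=n_V .
\]

\begin{theorem}[\cite{AB}, \cite{B2}]\label{thm:AB}
Let $Y$ be an ungraded perverse coherent sheaf on $\CN$, represented by a bounded above complex $P$ of free modules. Then the cohomology of $\mathsf Z(P)$ in $\CQ$ is concentrated in degree $0$, and $Y\mapsto H^0\mathsf Z(P)$ is an equivalence onto $\CQ$.
\end{theorem}

Indeed, \cite[Theorems 1 and 2]{B2} give an equivalence $D^b(\CQ)\cong D^b(\coh^G\CN)$ which takes $\CQ$ to the perverse heart. It is obtained from the equivalence of \cite{AB} by direct image under the Springer resolution. So it sends $\mathsf Z(P)$ to $P$ for bounded $P$, and the above formulation results by truncating $P$ far to the left.

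All morphisms between graded free modules are obtained from $G$-module maps and the $\xi_V$ by sums, compositions and tensor products. Hence $V\otimes\CO_\CN(j)\mapsto Z_V\{j\}$ lifts $\mathsf Z$ to a monoidal functor with values in $\CP^\mix$. Applying it to graded free resolutions, we obtain an exact functor
\[
\Upsilon:\CA_0\to\CQ^\mix
\]
which lifts the equivalence of Theorem \ref{thm:AB}. It satisfies
\begin{equation}\label{eq:Ups}
\Upsilon(Y(j))=\Upsilon(Y)\{j\},\quad \Upsilon(V\otimes Y)=Z_V*\Upsilon(Y),\quad \Upsilon(\xi_V\otimes1)=n_V*1 .
\end{equation}

\subsection{Weights}
If $L\in\CA_0$ is simple, then $\Upsilon(L)$ is the image of a simple object of $\CP^\mix$. The latter is pure, and we denote its weight by $w(L)$. We have $w(L(j))=w(L)+j$. Let $L_\lambda$ be the simple object with label $\lambda$ and weight $0$.

\begin{lemma}\label{lem:mixed}
Let $L,L'\in\CA_0$ be simple. If there is a non-zero morphism $L\to L'[i]$ in $D^b(\coh^{G\times\BC^\times}\CN)$, then $w(L')\leqq w(L)-i$.
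\end{lemma}
\begin{proof}
This is clear for $i\leqq0$. Consider an extension $0\to L'\to Y\to L\to0$ with $w(L')\geqq w(L)$. The object $\Upsilon(Y)$ is the image of a mixed perverse sheaf. This sheaf has a weight filtration with geometrically semisimple subquotients \cite[5.3.5, 5.3.8]{BBD}, so the extension splits in $\CQ$. By Theorem \ref{thm:AB} it splits without the grading, hence also with it. This settles $i=1$.

By reordering a composition series, we see that any $Y\in\CA_0$ has a subobject $Y'$ whose constituents have weights $<w(L)$, while those of $Y/Y'$ have weights $\geqq w(L)$. Let $i>1$. By (P1), a morphism $L\to L'[i]$ factors as $L\to Y[1]\to L'[i]$ with $Y\in\CA_0$. The first arrow factors through $Y'[1]$ by the case $i=1$. Now apply induction to the constituents of $Y'$.
\end{proof}

We regard the objects of $\CA_0$ as objects of $\DD$ through the embedding $\iota:\CN\to\Gg$.

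\begin{proposition}\label{prop:weights}
\begin{itemize}
\item[(i)] The category $\DD$ has a bounded $t$-structure whose heart $\CA$ has finite length, with simple objects $L_\lambda(j)$. The functor $\iota_*$ and tensoring by $G$-modules are $t$-exact.
\item[(ii)] Say that $Y\in\DD$ has weights $\leqq0$ (resp.\ $\geqq0$) if the constituents of ${}^pH^k(Y)$ have weights $\leqq k$ (resp.\ $\geqq k$) for all $k$. If $Y$ has weights $\leqq0$ and $Y'$ has weights $\geqq0$, then
\[
\Hom(Y,Y'[i](j))=0\qquad(i+j>0).
\]
\end{itemize}
\end{proposition}
\begin{proof}
The cone $\CN$ is the complete intersection defined by the basic invariants. Hence $\iota^*\iota_*L_\lambda$ is an iterated extension of $L_\lambda$ and of objects $L_\lambda[k](-s)$ with $k>0$ and $s\geqq2k$. By adjunction, $\Hom(\iota_*L_\lambda,\iota_*L_{\lambda'}[i](j))$ vanishes for $i<0$, and is the same as on $\CN$ for $i=0$. By Lemma \ref{lem:mixed} it vanishes for $i+j>0$, since then $(i-k)+(j+s)>0$.

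The objects $L_\lambda(j)$ generate $\DD$. They have no negative extensions and they satisfy Schur's lemma. Therefore their iterated extensions form the heart of a bounded $t$-structure, in which they are the simple objects. The assertions on exactness follow from (P1). Statement (ii) reduces to the case of simple objects, which we have just treated.
\end{proof}

\subsection{Highest weights}
\begin{lemma}\label{lem:Tor}
\begin{itemize}
\item[(i)] If $V(\lambda')$ occurs in $\Tor^S(L_\lambda,\BC)$, then $\lambda'\leqq\lambda$. The coefficient of $V(\lambda)$ in the graded Euler characteristic of $\Tor^S(L_\lambda,\BC)$ is non-zero.
\item[(ii)] For $Y\in\DD$, the highest weights in $\Tor^S(Y,\BC)$ all belong to $\Lambda_\delta$ if and only if the labels of the constituents of $Y$ all belong to $\Lambda_\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Embed the Springer resolution in the product of $\Gg$ with the flag variety, and use the Koszul resolution of its structure sheaf. This shows that the part of $J_\lambda\otimes^L_S\BC$ of degree $2k$ is, up to shift, the cohomology on the flag variety of $\CO(\lambda)\otimes\bigwedge^k\mathfrak b^-$. For $k=0$ this is $V(\lambda)$. By Bott's theorem, any $V(\lambda')$ which occurs has $\lambda'+\rho\in W(\lambda+\rho-\gamma)$, where $\gamma$ is a sum of distinct positive roots. Since $\rho-\gamma$ is a weight of the $\Gg$-module with highest weight $\rho$, we get $\lambda'\leqq\lambda$. So both assertions hold for $J_\lambda$. They follow for $L_\lambda$ from (P2) by induction on $\lambda$.

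(ii) The set $\delta+\Sigma$ is convex and $W$-stable. Hence $\Lambda_\delta$ is closed under passing to smaller dominant weights, and sufficiency follows from (i).

For necessity, let $\lambda$ be maximal among the labels of the constituents of $Y$. It is enough to show that $F(Y)\ne0$, where $F=\Hom_G(V(\lambda),-\otimes^L_S\BC)$. By (i), $F$ kills the constituents with other labels. Let $t$ be maximal with $H^tF(L_\lambda)\ne0$, and let $k$ be maximal such that the label $\lambda$ occurs in ${}^pH^k(Y)$. Then $H^{t+k}F(Y)=H^tF({}^pH^k(Y))$. This group maps onto $H^tF(L_\lambda(j))\ne0$, where $L_\lambda(j)$ is the uppermost factor with label $\lambda$ in a composition series.
\end{proof}

\subsection{Duality}
Let $\omega$ be a Chevalley involution of $G$. For $Y\in\DD$ put
\[
\beta(Y)=\omega^*\RHom_S(Y,S)[r](-2\nu-2r).
\]
The degrees of the basic invariants add up to $2\nu+2r$. So on $\CN$ this functor is $\omega^*\RHom_{\CO_\CN}(-,\CO_\CN)$, and it is an exact anti-equivalence of $\CA$. Since $\omega^*V^*\cong V$, we have $\beta(V\otimes Y)\cong V\otimes\beta(Y)$. Under this isomorphism $\beta$ takes $\xi_V\otimes1$ to $-\xi_V\otimes1$. When $H$ is present we let $\omega$ act on it by inversion, and the same formulas hold for $G\times H$-modules $V$.

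\begin{lemma}\label{lem:dual}
We have $\beta(L_\lambda)\cong L_\lambda$. Moreover, $V(\lambda)\otimes\one$ has weight $0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:Tor} (i), $\beta$ preserves labels. Let $\gr_k$ be the subquotients of the monodromy filtration of $\xi_V$ on $V\otimes\CO_\CN$. By Gabber's theorem \cite[5.1.2]{BB}, the monodromy filtration of $Z_V$ is its weight filtration. Hence the constituents of $\gr_k$ have weight $k$. On the other hand $\beta(\gr_k)\cong\gr_{-k}$. By Theorem \ref{thm:AB}, each $L_\lambda$ occurs up to shift in some $V\otimes\CO_\CN$. Therefore $\beta(L_\lambda)$ has weight $0$, which proves the first assertion.

It follows that a simple object has weight $0$ exactly when it is fixed by $\beta$. The second assertion now results from $\RHom_S(\BC,S)=\BC[-2\nu-r](4\nu+2r)$.
\end{proof}

\section{Purity}
\subsection{Two complexes}
Let $V_1,\dots,V_d$ be $G$-modules, and let $L\in\CA_0$ be simple of weight $0$. Put $\Psi=V_1\otimes\dots\otimes V_d\otimes L$. The maps $\xi_{V_a}$ induce commuting morphisms $\xi_a:\Psi\to\Psi(2)$. For $J\subset\{1,\dots,d\}$, let $\Psi_J$ be the image in $\CA_0$ of
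\[
\prod_{a\in J}\xi_a:\Psi(-|J|)\to\Psi(|J|).
\]
For $a\notin J$ we have a natural surjection $\Psi_J(-1)\to\Psi_{J\cup\{a\}}$ and a natural injection $\Psi_{J\cup\{a\}}\to\Psi_J(1)$. With the usual signs, the surjections define a complex $I_*$ and the injections define a complex $I_!$, with terms
\[
I_*^{-c}=\bigoplus_{|J|=d-c}\Psi_J(-c)\otimes\det\BC^J,\qquad
I_!^{c}=\bigoplus_{|J|=d-c}\Psi_J(c)\otimes\det\BC^J .
\]

\begin{theorem}\label{thm:purity}
The constituents of $H^k(I_*)$ have weights $\leqq k$, and those of $H^k(I_!)$ have weights $\geqq k$.
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{Nearby and vanishing cycles}\label{ss:nearby}
Let $f$ be a function on a variety. Let $i$ and $j$ be the inclusions of its zero locus and of the complement. The unipotent nearby and vanishing cycle functors $\psi$, $\phi$ are exact on mixed perverse sheaves. They come with morphisms ${\rm can}:\psi\to\phi$ and ${\rm var}:\phi\to\psi\{2\}$, whose composite is the logarithm of the monodromy. On bounded complexes of perverse sheaves, $i^*$ and $i^!$ are computed by the complexes of exact functors
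\begin{equation}\label{eq:glue}
[\psi\xrightarrow{\rm can}\phi]\ \text{ in degrees }-1,0,\qquad
[\phi\xrightarrow{\rm var}\psi\{2\}]\ \text{ in degrees }0,1 .
\end{equation}
This is part of Beilinson's gluing construction \cite{Be}, which connects these complexes by natural quasi-isomorphisms to $[j_!j^*\to{\rm id}]$ and $[{\rm id}\to j_*j^*]$. In particular, can is surjective on a perverse sheaf $\CK$ if and only if ${}^pH^0(i^*\CK)=0$, that is, if and only if $\CK$ has no non-zero quotient supported on $f=0$. Dually, var is injective if and only if $\CK$ has no non-zero subobject supported there.

\subsection{A pure sheaf}
Let $\CG$ be the Bruhat--Tits group scheme over $\BA^1$ which is the dual group away from $0$ and has Iwahori level at $0$. Its affine Grassmannian $\Gr_\CG$ is ind-proper over $\BA^1$, with fiber $\Fl$ at $0$ (see \cite{G}, \cite{Z}). Over $\BA^1\setminus\{0\}$ it is a constant family of ordinary affine Grassmannians. Take the constant family of Satake sheaves of $V$, normalized to be perverse of weight $0$, and let $\CK_V$ be its intermediate extension to $\Gr_\CG$. Then $\psi\CK_V=Z_V\{-1\}$.

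Let $\mathbf Y$ classify points $(x_1,\dots,x_d)\in\BA^d$ together with a $\CG$-torsor trivialized away from $x_1,\dots,x_d,0$. Its fiber over $0\in\BA^d$ is $\Fl$. Let $\widetilde{\mathbf Y}$ classify chains of $d+1$ modifications of the trivial torsor, performed successively at $x_1,\dots,x_d,0$. Composing the modifications gives an ind-proper map $\pi:\widetilde{\mathbf Y}\to\mathbf Y$ over $\BA^d$.

Let $\CF\in\CP^\mix$ be the simple object representing $\Upsilon(L)$, and form the twisted product
\[
\widetilde\CK=\CK_{V_1}\widetilde\boxtimes\cdots\widetilde\boxtimes\,\CK_{V_d}\widetilde\boxtimes\,\CF
\]
on $\widetilde{\mathbf Y}$. After pull-back along smooth surjections compatible with the maps to $\BA^d$, it agrees with the ordinary external product on $\Gr_\CG^d\times\Fl$. So it is perverse and pure of weight $0$.

Let $\CK$ be the intermediate extension of the restriction of ${}^pH^0(\pi_*\widetilde\CK)$ to the open set $x_1\cdots x_d\ne0$. It is pure of weight $0$. By the decomposition theorem it is a direct summand of $\pi_*\widetilde\CK$ over $\overline{\mathbb F}_q$ (see \cite[5.3, 5.4]{BBD}).

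Let $\psi_a$, $\phi_a$ be the functors attached to $x_a$. For $J\subset\{1,\dots,d\}$ put
\[
\CK_J=\eta_1\cdots\eta_d\,\CK,\qquad \eta_a=\phi_a\ (a\in J),\quad\eta_a=\psi_a\ (a\notin J).
\]
The morphisms can and var in the various directions connect these perverse sheaves on $\Fl$. Morphisms in different directions commute by functoriality.

The functor $\psi_1\cdots\psi_d$ is $t$-exact, and it depends only on the restriction to $x_1\cdots x_d\ne0$. It commutes with proper direct image and smooth pull-back, and on an external product it acts factor by factor. Hence
\begin{equation}\label{eq:empty}
\CK_\emptyset\cong Z_{V_1}*\dots*Z_{V_d}*\CF\{-d\},
\end{equation}
and the logarithm of the monodromy of $\psi_a$ is induced by $n_{V_a}$.

\begin{lemma}\label{lem:canvar}
For $a\notin J$, the morphism ${\rm can}:\CK_J\to\CK_{J\cup\{a\}}$ is surjective, and ${\rm var}:\CK_{J\cup\{a\}}\to\CK_J\{2\}$ is injective.
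\end{lemma}
\begin{proof}
We may work over $\overline{\mathbb F}_q$, and we use descending induction on $a$. The functor $\eta_1\cdots\eta_{a-1}$ is exact. So it suffices to show that $\eta_{a+1}\cdots\eta_d\CK$ has no non-zero quotient or subobject supported on $x_a=0$. By this statement for larger indices, the sheaf in question is both a quotient and a subobject of $\CK'=\psi_{a+1}\cdots\psi_d\CK$. Hence it is enough to treat $\CK'$.

Let $i_a$ denote the inclusions of the loci $x_a=0$, and consider the base change morphism
\[
i_a^*\,\psi_{a+1}\cdots\psi_d\to\psi_{a+1}\cdots\psi_d\,i_a^* .
\]
It is invertible on an external product, because there the functors act on different factors. By smooth and proper base change it is invertible on $\pi_*\widetilde\CK$, hence on the direct summand $\CK$. Since $\CK$ is an intermediate extension, we have ${}^pH^0(i_a^*\CK)=0$. It follows that ${}^pH^0(i_a^*\CK')=0$, which is the assertion on quotients.

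The Verdier dual of $\CK$ is a sheaf of the same kind, and nearby cycles commute with duality. This gives the assertion on subobjects.
\end{proof}

\subsection{Proof of Theorem \ref{thm:purity}}
By Lemma \ref{lem:canvar}, $\CK_J$ is the image of $\prod_{a\in J}n_{V_a}$ acting on $\CK_\emptyset$, and the maps can and var are the natural surjections and injections. By \eqref{eq:Ups} and \eqref{eq:empty} we obtain compatible isomorphisms
\[
\CK_J\cong\Upsilon(\Psi_J(|J|-d))
\]
in $\CQ^\mix$.

Let $i:\Fl\to\mathbf Y$ be the inclusion of the fiber over $0$. Apply \eqref{eq:glue} successively to $x_d,\dots,x_1$. This shows that $i^*\CK$ is computed by the total complex of the cube $(\CK_J,{\rm can})$, with $\CK_J$ in degree $|J|-d$. Likewise $i^!\CK$ is computed by the cube of the maps var, with $\CK_J\{2(d-|J|)\}$ in degree $d-|J|$. Thus in $\CQ^\mix$ we have
\[
\Upsilon H^k(I_*)\cong{}^pH^k(i^*\CK),\qquad \Upsilon H^k(I_!)\cong{}^pH^k(i^!\CK).
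\]
Since $\CK$ is pure of weight $0$, the complex $i^*\CK$ has weights $\leqq0$, and $i^!\CK$ has weights $\geqq0$. By \cite[5.4.1]{BBD} their $k$-th perverse cohomology sheaves have weights $\leqq k$ and $\geqq k$ respectively. This is the assertion of the theorem.\qed

\section{Perverse Clifford modules}
\subsection{Simple modules}
We restore the torus $H$. The simple objects of $\CA$ of weight $0$ are now the $L_\lambda\otimes\chi$, where $\chi$ is a character of $H$.

By Proposition \ref{prop:weights}, the monoidal category of graded equivariant free $S$-modules of finite rank acts on $\DD$ by $t$-exact functors. The ring $C$ is an algebra in this monoidal category, and $\DD_C$ is the category of $C$-module objects in the standard $\infty$-categorical enhancement of $\DD$. The truncation functors commute with the action, so they lift to $\DD_C$. We obtain a bounded $t$-structure on $\DD_C$ for which the forgetful functor to $\DD$ is $t$-exact. Its heart $\CA_C$ is the category of $C$-modules in the abelian category $\CA$. In particular $\CA_C$ has finite length.

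Consider the $C$-modules $\Delta=C/CN^*$ and $\nabla=\Hom_S(C/NC,S)$. Their components of height $k$ are $\bigwedge^kN\otimes S(-k)$ and $\bigwedge^kN\otimes S(k)$ respectively. The space $N$ acts on $\Delta$ by exterior multiplication, and $N^*$ acts on $\nabla$ by contraction. There is a unique $C$-linear map $\Delta\to\nabla$ which is the identity in height $0$. By \eqref{eq:cliff} it is $\bigwedge^k\xi_N$ in height $k$. For a simple object $L\in\CA$ we define
\[
\CT(L)={\rm Im}(\Delta\otimes_SL\to\nabla\otimes_SL)\in\CA_C .
\]
As an object of $\CA$ it is the direct sum of the
\begin{equation}\label{eq:Tk}
\CT^k(L)={\rm Im}\Big(\textstyle\bigwedge^k\xi_N:\bigwedge^kN\otimes L(-k)\to\bigwedge^kN\otimes L(k)\Big),
\end{equation}
and its component of lowest height is $\CT^0(L)=L$.

\begin{lemma}\label{lem:simple}
The assignment $L\mapsto\CT(L)$ is a bijection between the isomorphism classes of simple objects of $\CA$ and those of $\CA_C$.
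\end{lemma}
\begin{proof}
Let $Y\in\CA_C$. Morphisms $\Delta\otimes_SL\to Y$ correspond to morphisms $L\to Y$ in $\CA$ whose image is killed by $N^*$. Morphisms $Y\to\nabla\otimes_SL$ correspond to morphisms $Y\to L$ in $\CA$ which kill $NY$. By the second adjunction, a non-zero submodule of $\CT(L)$ contains $\CT^0(L)$. Since $\CT^0(L)$ generates $\CT(L)$, the module $\CT(L)$ is simple.

Conversely, let $Y$ be simple, and let $L$ be a simple subobject of its component of lowest height. Then $\Delta\otimes_SL\to Y$ is surjective, so this component is equal to $L$. The projection onto it gives an injection $Y\to\nabla\otimes_SL$. Hence $Y\cong\CT(L)$.
\end{proof}

\subsection{Koszul complexes}
For $Y\in\DD_C$, let $Y_a\in\DD$ denote its component of height $a$. For $d\in\BZ$ we form the total complexes
\[
K_d(Y)=\bigoplus_{c\geqq0}\Sym^cN\otimes Y_{d-c}(-c)[c],\quad
K^d(Y)=\bigoplus_{c\geqq0}\Sym^cN\otimes Y_{d-c}(c)[-c].
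\]
The differential is the sum of that of $Y$ and the Koszul differential. The latter is given by the action of $N$ on $Y$ in the first case, and by the action of $N^*$ in the second. The sums are finite, so both complexes belong to $\DD$.

\begin{proposition}\label{prop:K}
If $L\in\CA$ is simple of weight $0$, then $K_d(\CT(L))$ has weights $\leqq0$, and $K^d(\CT(L))$ has weights $\geqq0$.
\end{proposition}
\begin{proof}
We may assume that $L$ has height $0$. In the filtration of $K_d(\CT(L))$ by $c$, the $c$-th subquotient lies in $\CA[c]$. Hence the perverse cohomology of $K_d(\CT(L))$ is the cohomology of the Koszul complex in $\CA$ whose term of degree $-c$ is
\begin{equation}\label{eq:term}
\Sym^cN\otimes\CT^{d-c}(L)(-c).
\end{equation}

Take $V_1=\dots=V_d=N$ in Section 4. The symmetric group $\mathfrak S_d$ then acts on $I_*$. It permutes the subsets $J$ of cardinality $k=d-c$ transitively, with stabilizer $\mathfrak S_c\times\mathfrak S_k$. Tensoring by $N$ is exact, so
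\[
\Psi_J\cong N^{\otimes c}\otimes{\rm Im}\big(\xi_N^{\otimes k}:N^{\otimes k}\otimes L(-k)\to N^{\otimes k}\otimes L(k)\big).
\]
Because of the factor $\det\BC^J$, taking invariants selects the symmetric part of the first factor and the alternating part of the second. By \eqref{eq:Tk}, the invariants in $I_*^{-c}$ are therefore \eqref{eq:term}. The differential moves one tensor factor from the symmetric part to the alternating part, so it is a non-zero multiple of the Koszul differential.

Thus our complex is isomorphic to a direct summand of $I_*$. In the same way, the complex in $\CA$ which computes the perverse cohomology of $K^d(\CT(L))$ is the $\mathfrak S_d$-invariant part of $I_!$. Both assertions now follow from Theorem \ref{thm:purity}.
\end{proof}

\subsection{A vanishing theorem}
The following result involves neither $\theta$ nor $\delta$.

\begin{theorem}\label{thm:vanish}
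If $L,L'\in\CA$ are simple of weight $0$, then in $D(C)$ we have
\[
\Hom(\CT(L),\CT(L')[i](j))=0\qquad(i+j>0).
\]
\end{theorem}
\begin{proof}
Represent $\CT(L)$ and $\CT(L')$ by bounded complexes $Y$, $Y'$ which are free over $S$. By \eqref{eq:RHom}, the groups in question are the cohomology of the $G\times H$-invariants in
\[
\bigoplus_{a,b,c}\Hom_S(Y_a,Y'_b)\otimes\Sym^cM^* .
\]
Give the summand indexed by $(a,b,c)$ the filtration degree $a+b+c$. The differentials of $Y$ and $Y'$ preserve this degree. The rest of the differential has four parts, each of which raises $c$ by $1$.
\begin{itemize}
\item Precomposition with the action of $N$ lowers $a$ by $1$, and postcomposition with the action of $N^*$ lowers $b$ by $1$. These two parts preserve the filtration degree.
\item Precomposition with $N^*$ raises $a$ by $1$, and postcomposition with $N$ raises $b$ by $1$. These two parts raise the filtration degree by $2$.
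\end{itemize}
We obtain a filtration by subcomplexes, which is finite in each bidegree $(i,j)$. Since $R=\Sym N^*\otimes\Sym N$, the associated graded complex is
\[
\bigoplus_{d,d'}\Hom_S\big(K_d(Y),K^{d'}(Y')\big).
\]
By Propositions \ref{prop:K} and \ref{prop:weights} (ii), its invariants have no cohomology in the bidegrees with $i+j>0$.
\end{proof}

\section{Exotic sheaves}
\subsection{Vector bundles}
We define
\[
\CE_\lambda=\Phi(\CT(L_\lambda)),\qquad \Theta_\delta=\{\lambda\in\Lambda^+\mid\CT(L_\lambda)\in\CW_\delta\}.
\]
Since $L_\lambda$ is a summand of $\CT(L_\lambda)$ in $\CA$, Lemma \ref{lem:Tor} gives $\Theta_\delta\subset\Lambda_\delta$. In particular $\Theta_\delta$ is finite.

\begin{proposition}\label{prop:bundle}
For every $\lambda\in\Lambda^+$, the complex $\CE_\lambda$ is a vector bundle placed in degree $0$.
\end{proposition}
\begin{proof}
Let $V$ be an irreducible $G\times H$-module. By Lemma \ref{lem:dual}, $V\otimes\one$ is simple of weight $0$. The map $\xi_N$ vanishes on $N\otimes V\otimes\one$, so $\CT(V\otimes\one)=V\otimes\one$. Applying Theorem \ref{thm:vanish} for all $V$, we find
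\[
\Ext^i_C(\one,\CT(L_\lambda))_j=\Ext^i_C(\CT(L_\lambda),\one)_j=0\qquad(i+j>0).
\]
By Proposition \ref{prop:window} (ii), neither $\CE_\lambda$ nor its derived dual has cohomology in positive degrees. As $X$ is smooth, $\CE_\lambda$ is a perfect complex. All its derived fibers are then concentrated in degree $0$, so it is locally free.
\end{proof}

\begin{proposition}\label{prop:generate}
The triangulated category $\CW_\delta$ is generated by the objects $\CT(L_\lambda\otimes\chi)(j)$ with $(\lambda,\chi)\in\widetilde\Theta_\delta$ and $j\in\BZ$. Their classes form a basis of its Grothendieck group.
\end{proposition}
\begin{proof}
Let $Y\in\CW_\delta$. By Lemma \ref{lem:nilp} we have $Y\in\DD_C$. If $\CT$ is a constituent of $Y$ in $\DD_C$, then the constituents of $\CT$ in $\DD$ are among those of $Y$. By Lemma \ref{lem:Tor} (ii) we get $\CT\in\CW_\delta$. Hence the $t$-structure of $\DD_C$ restricts to $\CW_\delta$, and its heart is a Serre subcategory of $\CA_C$. By Lemma \ref{lem:simple}, the simple objects of this heart are the ones listed.
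\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\sigma,\tau\in\widetilde\Theta_\delta$, and let $\CT_\sigma$, $\CT_\tau$ be the corresponding simple objects of $\CA_C$. By \eqref{eq:dict} we have
\[
\Ext^n(\CE_\sigma,\CE_\tau\langle k\rangle)=\Hom(\CT_\sigma,\CT_\tau[n+k](-k)).
\]
This vanishes for $n>0$ by Theorem \ref{thm:vanish}, and for $n<0$ by Proposition \ref{prop:bundle}. By Propositions \ref{prop:window} and \ref{prop:generate}, the $\CE_\sigma\langle k\rangle$ generate the equivariant derived category of $X$. In particular they generate the bundles associated with $G$-modules, and these generate $D^b(\coh X)$ up to direct summands. This proves (i).

Now let $n=0$. The objects $\CT_\sigma$, $\CT_\tau$ are simple in the heart of a $t$-structure. So the right side vanishes for $k<0$, and has dimension $\delta_{\sigma\tau}$ for $k=0$. This proves (ii). The definition of $\Theta_\delta$ and the above description of $A$ make no reference to $\theta$.

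For (iii) we repeat Kaledin's argument \cite[5.5]{BM}. Put $m=\dim X$. The simple graded $A$-modules correspond to the complexes $\CL_\sigma$, which are supported on the proper fiber over the vertex of the cone. By (ii), the $i$-th term of a minimal projective resolution of $\CL_\sigma$ is generated in degrees $\geqq i$. Hence $\Ext^i(\CL_\sigma,\CL_\tau\langle-k\rangle)\ne0$ implies $k\geqq i$. The symplectic form is $H$-invariant of degree $2$, so the canonical bundle is $\CO_X\langle-m\rangle$. Serre duality gives
\[
\Ext^i(\CL_\sigma,\CL_\tau\langle-k\rangle)^*\cong\Ext^{m-i}(\CL_\tau,\CL_\sigma\langle-(m-k)\rangle).
\]
Non-vanishing therefore also implies $m-k\geqq m-i$. Thus $k=i$, and $A$ is Koszul.\qed

\section{Canonical bases}
\subsection{Proof of Theorem \ref{thm:basis}}
For $Y\in D(S)$ we put
\begin{equation}\label{eq:ch}
\ch(Y)=v^{\nu+r}\sum_{i,j}(-1)^i\,[\Tor^S_i(Y,\BC)_j]\,(-v)^{-j}\in R(G\times H)[v^{\pm1}].
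\end{equation}
We define $\ch_\delta[\Phi Y]=\ch(Y)$ for $Y\in\CW_\delta$. By Proposition \ref{prop:window} this is well defined and $\BZ[v^{\pm1}]$-linear. By Proposition \ref{prop:generate}, the classes $[\CE_\sigma]$ form a basis of $K(X)$.

By Lemma \ref{lem:Tor} (i), the elements $\ch(L_\lambda\otimes\chi)$ are linearly independent over $\BZ[v^{\pm1}]$. The element $\ch(\CT(L))$ is the sum of $\ch(L)$ and of terms of greater height. So the $\ch_\delta[\CE_\sigma]$ are linearly independent too, and $\ch_\delta$ is injective.

From the definition of $\beta$ we have
\[
\ch(\beta Y)(v)=(-1)^r\ch(Y)(v^{-1}).
\]
Let $L$ be simple of weight $0$. By Lemma \ref{lem:dual}, $\beta$ takes the morphism in \eqref{eq:Tk} to itself up to sign. Hence $\beta(\CT^k(L))\cong\CT^k(L)$ for all $k$. It follows that each $\ch_\delta[\CE_\sigma]$ is fixed by $f(v)\mapsto(-1)^rf(v^{-1})$. This proves (i), and shows that the $[\CE_\sigma]$ are bar-invariant.

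By Theorem \ref{thm:main} we have $([\CE_\sigma],[\CE_\tau])\in\delta_{\sigma\tau}+v\BZ[[v]]$. Let $x=\sum_\sigma a_\sigma[\CE_\sigma]$ be non-zero and bar-invariant. Then $a_\sigma(v)=a_\sigma(v^{-1})$ for all $\sigma$. Let $-t\leqq0$ be the lowest exponent occurring in the $a_\sigma$, and let $c_\sigma$ be the coefficient of $v^{-t}$ in $a_\sigma$. The lowest term of $(x,x)$ is $(\sum_\sigma c_\sigma^2)\,v^{-2t}$. It is equal to $1$ exactly when $x=\pm[\CE_\sigma]$ for some $\sigma$. This proves (ii).

Finally, $\CE_\tau$ is the projective cover of $\CL_\tau$. So $([\CE_\tau],[F])$ is the graded multiplicity of $\CL_\tau$ in any equivariant exotic sheaf $F$, which gives the first two formulas in (iii). The last formula follows from Theorem \ref{thm:main} (iii).\qed

\subsection{Examples}
By (P1), every $\CE_\lambda$ is attached to a nilpotent orbit of $G$. The zero orbit gives the tautological bundles. If $G$ is a torus there is no other orbit, and we recover the tilting bundles of \cite{SV} on hypertoric varieties.

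In general the other orbits are needed. Let $G=GL_2$ and $N=\BC^2\otimes\BC^n$ with $n\geqq2$, so that $X$ is the cotangent bundle of the Grassmannian of planes in $\BC^n$. Choose $\delta$ so that
\[
\Lambda_\delta=\{(a,b)\mid n-1\geqq a\geqq b\geqq0\}.
\]
We have $\Tor^S(V(a,b),\BC)=V(a,b)\otimes\bigwedge\Gg$. So the zero orbit contributes the $\binom{n-1}2$ tautological bundles with $n-2\geqq a\geqq b\geqq1$.

The simple objects of weight $0$ attached to the regular orbit are indexed by their central character $c\in\BZ$. We denote them by $L^{(c)}$; the label of $L^{(c)}$ is $(\lceil c/2\rceil,\lfloor c/2\rfloor)$. A regular nilpotent element has rank one on $\BC^2$, so $\CT^k(L^{(c)})=\bigwedge^k\BC^n\otimes L^{(c+k)}$. Hence $\CT(L^{(c)})\in\CW_\delta$ exactly when $0\leqq c\leqq n-2$. Altogether
\[
|\Theta_\delta|=\binom{n-1}2+(n-1)=\binom n2,
\]
in agreement with the rank of the $K$-group of the Grassmannian.

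\end{document}
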